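\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm} \parskip1pt
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\R{\mathbb R} \def\Z{\mathbb Z} \def\N{\mathbb N}
\def\Q{\mathbb Q} \def\T{\mathbb T} \def\E{\mathbb E}
\def\supp{{\rm supp}\,}
\def\Ad{{\rm Ad}\,}
\def\Aut{{\rm Aut}}
\def\Fix{{\rm Fix}}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\fa{\mathfrak a} \def\fg{\mathfrak g} \def\fm{\mathfrak m}
\def\fs{\mathfrak s} \def\fv{\mathfrak v}

\begin{document}

\title{On the embedding problem for probability measures on locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the almost connected, second countable, locally compact groups on which every infinitely divisible probability measure is embeddable in a continuous convolution semigroup. They are the groups whose identity component becomes a Lie group on factoring out a central torus, possibly of infinite dimension (Theorem~\ref{class}). On every almost connected group, embeddability holds up to a translation. These results rest on a criterion, valid for all second countable locally compact groups, in which the only condition concerns the totally disconnected quotient (Theorem~\ref{main}). The criterion characterises the embeddable measures on Lie groups with arbitrarily many components. We show by an example that on such groups an infinitely divisible measure need not have any embeddable translate (Theorem~\ref{example}).
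\end{abstract}

\section{Introduction}

All locally compact groups in this paper are second countable. For such a group $G$ let $G^0$ be the identity component, and let $P(G)$ be the convolution semigroup of probability measures on $G$, with the topology of weak convergence. We identify $x\in G$ with the point mass $\delta_x$. A measure $\mu\in P(G)$ is {\it infinitely divisible} if it has an $n$th root for each $n\in\N$. It is {\it embeddable} if $\mu=\mu_1$ for a continuous convolution semigroup $\{\mu_t\}_{t\geq0}$, where $\mu_0$ may be any idempotent. The embedding problem asks which groups have the {\it embedding property}, meaning that the first condition implies the second; see \cite{H}, Chapter~III, and the survey \cite{M}.

There are two difficulties. The first is that a compact connected abelian group can have elements lying on no one-parameter subgroup, so that in general one can hope to embed only a translate of $\mu$. This can be done when the roots of $\mu$ and their intermediate powers form a relatively compact set (see \cite{H} and \cite{Y}). The second is that this set is often not relatively compact. Dani and McCrudden overcame this for connected Lie groups having a linear representation with discrete kernel (\cite{DM-inv}, \cite{DM-adv}). Dani, Guivarc'h and Shah \cite{DGS} treated connected Lie groups that are central extensions of almost algebraic groups, allowing a torus in the kernel, for measures having no idempotent factor modulo the torus.

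We consider the problem on general locally compact groups, where both difficulties occur together and the group need not be connected.

\begin{definition}
{\rm We call $\mu\in P(G)$ {\it nearly embeddable} if $\mu=x\nu_1$, where $\{\nu_t\}$ is a continuous convolution semigroup and $x$ belongs to a compact connected abelian subgroup $S$ whose elements commute with all the $\nu_t$.}
\end{definition}

Since $S$ is divisible, there is then a homomorphism $\varphi:\Q\to S$ with $\varphi(1)=x$, and $r\mapsto\varphi(r)\nu_r$ is a rational embedding of $\mu$. If $x$ lies on a one-parameter subgroup $\{y_t\}$ of $S$, then $\{y_t\nu_t\}$ is a continuous embedding of $\mu$.

\begin{theorem}\label{main}
Let $G$ be a locally compact group and $\mu\in P(G)$. The following are equivalent.

i) There are $n$th roots $\rho_n$ of $\mu$, $n\in\N$, such that the image of $\{\rho_n^k\mid 1\leq k\leq n\}$ in $P(G/G^0)$ is relatively compact.

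ii) There are $n$th roots $\rho_n$ of $\mu$, $n\in\N$, such that $\{\rho_n^k\mid 1\leq k\leq n\}$ is relatively compact in $P(G)$.

iii) $\mu$ is nearly embeddable.
\end{theorem}

\begin{corollary}\label{lie}
On a Lie group $G$, with any countable number of components, a probability measure is embeddable if and only if it satisfies condition (i) of Theorem~\ref{main}.
\end{corollary}

Recall that $G$ is {\it almost connected} if $G/G^0$ is compact.

\begin{corollary}\label{almost}
Suppose that $G$ is almost connected or, more generally, that it has an open normal almost connected subgroup $G_1$ such that $G/G_1$ is isomorphic to a subgroup of $GL(d,\Z)$ for some $d$. Then every infinitely divisible probability measure on $G$ is nearly embeddable. If moreover $G^0$ is a Lie group, then $G$ has the embedding property.
\end{corollary}

The conjecture for connected Lie groups, recalled in \cite{DGS}, is a special case. Our concern is with what happens beyond that class, where the answer is no longer always affirmative. By a {\it torus} we mean a product of finitely or countably many copies of the circle group $\T$.

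\begin{theorem}\label{class}
An almost connected locally compact group $G$ has the embedding property if and only if the center of $G$ contains a torus $T$ such that $G^0/T$ is a Lie group. In particular, the connected locally compact groups with the embedding property are precisely the central extensions of connected Lie groups by tori.
\end{theorem}

For example, $SU(2)^{\N}$ does not have the embedding property, although it is compact and each of its elements lies on a one-parameter subgroup. The group $\T^{\N}$ has the property, but its extension by the inversion automorphism does not.

Finally, the condition on $G/G^0$ cannot be dropped, even if we allow arbitrary translations and assume $G$ to be a Lie group.

\begin{theorem}\label{example}
There is a one-dimensional Lie group carrying an infinitely divisible probability measure of which no translate is embeddable.
\end{theorem}

The plan of conjugating the roots into a compact set is due to Dani and McCrudden, and \S\,3 adapts their arguments from \cite{DM-mz}, \cite{DM-inv} and \cite{DM-adv} to disconnected groups. It yields roots of sheared copies of $\mu$, rather than of $\mu$. The idea of controlling the shears through the Fourier decay produced by rotations comes from \cite{DGS}. There the projection of $\mu$ to a vector group is invariant under the rotations. No such invariance is available when $G$ acts nontrivially on the compact group in which the shears take values, and in \S\,5 we obtain the decay by averaging over time along a convolution semigroup. In \S\,6 we compare $\mu$ with its limits under shears. This is where idempotent factors cause trouble, and we deal with them using cyclotomic relations and the divergence of $\sum1/q$ over the primes. Theorem~\ref{main} is proved in \S\,7 and the other results in \S\,8.

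\section{Some generalities on roots}

Relatively compact sets of probability measures will be called {\it tight}, and relatively compact subsets of groups {\it bounded}. We write $\omega_J$ for the normalised Haar measure of a compact group $J$, and $\check\lambda$ for the image of $\lambda$ under inversion. Normalisers and centralisers are denoted by $N_G(\cdot)$ and $Z_G(\cdot)$. Throughout, $H$ is the smallest closed subgroup containing $\supp\mu$. We use the following known facts.

\medskip
(a) Let $\{\lambda_i\lambda_i'\}$ be tight. Then $\{\lambda_ix_i^{-1}\}$ is tight for suitable $x_i\in G$. If one of $\{\lambda_i\}$, $\{\lambda_i'\}$ is tight, so is the other (\cite{P}, Chapter~III, Theorems~2.1 and~2.2).

(b) An $n$th root of $\mu$ is supported on a coset $xH$ with $x\in N_G(H)$ and $x^n\in H$ (\cite{DS}, Lemma~2.2).

(c) A connected group acting continuously by automorphisms on a compact group acts by inner automorphisms (\cite{I}; see also \cite{HM}, Chapter~9).

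\begin{definition}
{\rm A sequence $\{n_j\}$ in $\N$ is {\it divisible} if every natural number divides $n_j$ for all large $j$. A {\it root sequence} of $\mu$ consists of such a sequence together with measures $\rho_j$ satisfying $\rho_j^{n_j}=\mu$. It is {\it tight} if $\{\rho_j^k\mid j\in\N,\ 0\leq k\leq n_j\}$ is tight. If $M$ is a closed subgroup normalised by the supports of the $\rho_j$, the sequence is {\it tight modulo} $M$ when its image in $N_G(M)/M$ is tight. A {\it refinement} is a root sequence obtained by passing to a subsequence and replacing $(\rho_j,n_j)$ by $(\rho_j^{m_j},n_j/m_j)$, for some divisors $m_j$ of $n_j$.}
\end{definition}

Refinement preserves tightness modulo $M$. By (a) we can choose $x_{j,k}\in\supp\rho_j^k$, for $0\leq k\leq n_j$, such that $\{\rho_j^kx_{j,k}^{-1}\}$ is tight. We call these {\it centering elements}. The sequence is tight modulo $M$ if and only if the centering elements are bounded modulo $M$, that is, if and only if
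\begin{equation}\label{dec}
\rho_j^k=\tau_{j,k}m_{j,k},\quad\hbox{with $\{\tau_{j,k}\}$ tight and $m_{j,k}\in M$.}
\end{equation}
If $\{\rho_j^ky_{j,k}^{-1}\}$ is tight, for any $y_{j,k}\in G$, then by (a) so is $\{y_{j,k}\rho_j^{n_j-k}\}$. On multiplying the two we see that
\begin{equation}\label{conj}
\{y_{j,k}\,\mu\,y_{j,k}^{-1}\}\ \hbox{ is tight.}
\end{equation}

The next proposition is a form of a classical result.

\begin{proposition}\label{limit}
Let $\{n_j\}$ be divisible, let $\sigma_j\in P(G)$, and suppose that $\{\sigma_j^k\mid 0\leq k\leq n_j\}$ is tight. Along a subsequence, $\pi_r=\lim_j\sigma_j^{rn_j}$ exists for all rational $r>0$. There are a compact subgroup $J$, a compact connected abelian subgroup $S$ centralising $J$, and a continuous convolution semigroup $\{\nu_t\}$ with $\nu_0=\omega_J$, such that

i) the limit points of $\pi_r$ as $r\to0$ form the group $\{s\omega_J\mid s\in S\}$;

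ii) the elements of $S$ commute with all the $\nu_t$, and $\pi_r\in S\nu_r$ for all $r$.

\noindent In particular $\pi_1$ is nearly embeddable.
\end{proposition}

\proof A diagonal argument gives the limits. They satisfy $\pi_r\pi_s=\pi_{r+s}$, and $\{\pi_r\mid r\leq1\}$ is tight. For such a family it is known that the limit points as $r\to0$ form a compact connected abelian group $\Omega=\{x\omega_J\mid x\in J'\}$, where $J$ is a normal subgroup of a compact group $J'$ and $\Omega\cong J'/J$. Moreover there is a continuous semigroup $\{\nu_t\}$ commuting with $\Omega$, with $\nu_0=\omega_J$ and $\pi_r\in\Omega\nu_r$. (See \cite{H}, Theorems~3.5.1 and~3.5.4, and also \cite{Y} and \cite{L}, \S\,3.)

Let $S=Z_{J'}(J)^0$. By (c), $S$ maps onto $J'/J$. Its commutator subgroup lies in $J\cap S$, which is central in $S$. Being compact, connected and nilpotent, $S$ is abelian. The assertions follow, since $\nu_t=\omega_J\nu_t=\nu_t\omega_J$. \hfill$\Box$

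\section{Roots on groups with a Lie identity component}

\begin{lemma}\label{abelian}
Let $B$ be a closed normal subgroup of $G$ isomorphic to $\R^d$ or $\Z^d$, and let $\{\rho_j\}$ be a root sequence of $\mu$ that is tight modulo $B$.

i) There are $z_j\in B_1=Z_B(H)$ such that the root sequence $\{z_j\rho_jz_j^{-1}\}$ is tight.

ii) If $Z_G(B)$ is open, then some refinement of $\{\rho_j\}$ is tight.
\end{lemma}

\proof We write $B$ additively and view it in the vector space that it spans. Take a decomposition (\ref{dec}) with $m_{j,k}\in B$. By (\ref{conj}), the laws of $m_{j,k}-hm_{j,k}h^{-1}$, where $h$ has law $\mu$, form a tight family. Suppose that the $m_{j,k}$ are unbounded modulo $B_1$. Normalising a divergent sequence of them modulo the span of $B_1$, we get in the limit a vector not fixed by $H$. It is moved by a set of $h$ of positive $\mu$-measure, and for these $h$ the differences diverge. This contradicts tightness. We may therefore assume that $m_{j,k}\in B_1$.

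By (b), all elements of $\supp\rho_j$ induce the same automorphism $\alpha_j$ of $B_1$, and $\alpha_j^{n_j}=1$. The elements of $\supp\tau_{j,k}$ induce $\alpha_j^k$, and these supports all meet a fixed compact set. Hence $\{\alpha_j^k\}$ is bounded. Omitting $j$ from the notation, we have, for $0\leq k,l<n$,
$$\rho^{k+l}=\tau_k\tau_l\cdot(\alpha^{-l}m_k+m_l).$$
This measure also equals $\tau_{k+l}m_{k+l}$ if $k+l<n$, and $\mu\tau_{k+l-n}m_{k+l-n}$ otherwise. So, with indices read modulo $n$, the vectors $m_{k+l}-\alpha^{-l}m_k-m_l$ are bounded, uniformly in $j$, $k$ and $l$. Averaging over $k$ shows that $m_l-(1-\alpha^{-l})\bar m$ is bounded, where $\bar m$ is the mean of the $m_k$. Choose $z\in B_1$ within a bounded distance of $\bar m$. Then the measures $z\rho^lz^{-1}=\tau_l\cdot(\alpha^{-l}z+m_l-z)$ form a tight family. This proves (i).

If $Z_G(B)$ is open, compact subsets of $G$ induce only finitely many automorphisms of $B$. The $\alpha_j$ then have bounded order, and after a refinement they are trivial. Now $z_j$ commutes with $\rho_j$, and (ii) follows from (i). \hfill$\Box$

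\begin{lemma}\label{central}
Let $M$ be a closed connected Lie subgroup of $G$ centralising $H$. If a root sequence $\{\rho_j\}$ of $\mu$ is tight modulo $M$, then $\{z_j\rho_jz_j^{-1}\}$ is tight for suitable $z_j\in M$.
\end{lemma}

\proof Using the closed derived series of the radical of $M$, and the center of the quotient by the radical, we obtain a finite series of closed characteristic subgroups $M=M_0\supset M_1\supset\cdots\supset\{e\}$. Each quotient $B=M_i/M_{i+1}$ is compact, or isomorphic to $\R^d$ or $\Z^d$, or connected and semisimple with trivial center. It suffices to show that a sequence tight modulo $M_i$ becomes tight modulo $M_{i+1}$ after conjugation by elements of $M_i$. We work in $N_G(M)/M_{i+1}$.

The compact case is clear, and the abelian cases are covered by Lemma~\ref{abelian}. In the semisimple case $\supp\rho_j$ induces an automorphism $\alpha_j$ of $B$ of finite order. The group $\Aut(B)$ has finitely many components and its identity component is $B$. So after conjugating by elements of $B$ we may assume that the $\alpha_j$ lie in a fixed maximal compact subgroup of $\Aut(B)$. In (\ref{dec}), $\supp\tau_{j,k}$ meets a fixed compact set and acts on $B$ as $\alpha_j^km_{j,k}^{-1}$. Hence the $m_{j,k}$ are bounded. \hfill$\Box$

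\begin{proposition}\label{liequot}
Suppose that $G^0$ is a Lie group with no nontrivial compact normal subgroup. Let $\{\rho_j\}$ be a root sequence of $\mu$ that is tight modulo $G^0$. Then, after a refinement, there are $z_j\in Z_{G^0}(H)^0$ such that $\{z_j\rho_jz_j^{-1}\}$ is tight.
\end{proposition}

\proof Let $G'$ be the closure of $[G^0,G^0]$. The quotient of $G^0/G'$ by its maximal compact subgroup is a vector group. On it $G$ acts through the totally disconnected group $G/G^0$, and hence with open kernel. By Lemma~\ref{abelian}(ii) we may assume that the sequence is tight modulo $G'$.

Let $\fg$ be the Lie algebra of $G^0$ and $E$ the linear span of $\Ad H$ in ${\rm End}(\fg)$. For $x\in N_G(H)$ let $c(x)\in GL(E)$ be conjugation by $\Ad x$. We claim that $c$ is bounded in $GL(E)$ on the set of centering elements. If its norm were unbounded there, normalising would give in the limit a nonzero endomorphism of $E$. By (\ref{conj}) this would annihilate $\Ad(\supp\mu^m)$ for all $m\geq1$. These sets span a subalgebra, which contains the inverses of its invertible elements and so equals $E$. Thus the norm is bounded. Also, the image of our sequence under the homomorphism $\log|\det c|$ is a root sequence on $\R$, which is tight by Lemma~\ref{abelian}(i). So $|\det c|$ is bounded away from $0$ on the centering elements, and the claim follows.

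Let $R$ and $Q$ be the normaliser and the centraliser of $E$ in the real algebraic group $\Aut(\fg)$. By Chevalley's theorem on derived algebras (\cite{C}, Chapter~II, Theorem~15), $\Ad[G^0,G^0]$ is the identity component of an algebraic subgroup. It is therefore closed and equal to $\Ad G'$; it is also normal in $\Aut(\fg)$. The image of $R$ in $GL(E)$ and the product $Q\,\Ad G'$ have finite index in real algebraic groups, and are closed. Put
$$M=\{g\in G'\mid \Ad g\in Q\},\qquad Z=G'\cap Z_{G^0}(G^0)\subset M.$$
Let $x$ range over the centering elements. By the claim, $\Ad x$ is bounded modulo $Q$. It is also bounded modulo $\Ad G'$. As $Q\,\Ad G'$ is closed, it is bounded modulo $Q\cap\Ad G'=\Ad M$. Choose $m\in M$ with $\Ad(xm^{-1})$ bounded, and write $xm^{-1}=bg$ with $b$ bounded and $g\in G'$. Then $g$ is bounded in $G'/Z\cong\Ad G'$. Thus the sequence is tight modulo $M$.

Now $M/Z\cong Q\cap\Ad G'$ has finitely many components, so $M^0Z$ has finite index in $M$. The group $Z$ is closed and central in a connected Lie group, hence compactly generated. Therefore $M^0Z/M^0$ is a finitely generated discrete abelian group. Applying Lemma~\ref{abelian}(ii) to its quotient by the torsion subgroup, we may assume that the sequence is tight modulo $M^0$.

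For $m\in M^0$ and $h\in H$, the commutator $\psi_m(h)=mhm^{-1}h^{-1}$ lies in the identity component of the center of $G^0$. By hypothesis this is a vector group. For each $h$ the map $m\mapsto\psi_m(h)$ is a homomorphism, and these homomorphisms have common kernel $M_1=Z_{M^0}(H)$. Hence $M^0/M_1$ is a vector group, $M_1$ is connected, and $\psi_m(h)$ is linear in the class of $m$. Take a decomposition (\ref{dec}) with $m_{j,k}\in M^0$. By (\ref{conj}) the laws of $\psi_{m_{j,k}}(h)$ under $\mu$ are tight. As in the proof of Lemma~\ref{abelian}, it follows that the $m_{j,k}$ are bounded modulo $M_1$. Lemma~\ref{central}, applied to $M_1$, completes the proof. \hfill$\Box$

\section{Compact extensions and shears}

In \S\S\,4--7, $G$ is any locally compact group and $\mu$ has a root sequence that is tight modulo $G^0$. For the structure theory used here see \cite{I} and \cite{HM2}.

Let $K$ be the largest compact normal subgroup of $G^0$. It is normal in $G$, and $G/K$ satisfies the hypothesis of Proposition~\ref{liequot}. Let $A$ be the center of $K$. By (c) we have $G^0=KZ_{G^0}(K)$, so $A$ is central in $G^0$ and $Z_{G^0}(K)/A\cong G^0/K$. Note that $G$ may act nontrivially on $A$. Its action on the countable dual group $\wh A$ has open stabilisers. Put
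$$L=HK,\qquad N=N_G(L),$$
and let $M$ be the preimage in $Z_{G^0}(K)$ of the identity component of the centraliser of $L/K$ in $G^0/K$. Thus $M$ is a central extension of a connected Lie group by $A$, and it is normalised by $N$.

Let $\fm$ and $\fa$ be the Lie algebras of $M$ and $A$, that is, their spaces of one-parameter subgroups. Then $\fa={\rm Hom}(\wh A,\R)$, and $W=\fm/\fa$ is the Lie algebra of $M/A$, of finite dimension. We write $\bar X$ for the class in $W$ of $X\in\fm$. For $\chi\in\wh A$ let $d\chi$ be the linear form on $\fa$ with $\chi(\exp X)=e^{i\,d\chi(X)}$. The group $N/K$ acts continuously on $\fm$ by ${\rm Ad}$. The induced representation $\alpha:N\to GL(W)$ is trivial on $L$.

For $X\in\fm$ and $h\in L$ we have $X-\Ad h(X)\in\fa$. So conjugation by $\exp X$ induces on $L$ the {\it shear}
$$\Theta_X(h)=\exp(X-\Ad h(X))\,h,$$
and $\Theta_{X+Y}=\Theta_X\Theta_Y$.

Apply Proposition~\ref{liequot} in $G/K$ and lift the conjugating elements to $M$. Each lift is the product of an element of $A$ and finitely many exponentials. As $K$ is compact, the factor from $A$ can be omitted without affecting tightness. We obtain a divisible sequence $\{n_j\}$, measures $\sigma_j\in P(N)$, each supported on a coset of $L$, and vectors $X_j\in\fm$, such that
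\begin{equation}\label{setting}
\{\sigma_j^k\mid 0\leq k\leq n_j\}\ \hbox{ is tight},\qquad \sigma_j^{n_j}=\Theta_{X_j}\mu .
\end{equation}
Pass to a subsequence and let $\pi_r$, $J$, $S$, $\nu_t$ be as in Proposition~\ref{limit}. Then $J\subset L$, and $\pi_1$ has the same image $\bar\mu$ in $P(N/K)$ as $\mu$. Put $\wt J=JA$.

The image $\alpha(\sigma_j)$ is a point mass $\alpha_j$ with $\alpha_j^{n_j}=1$. The limits $\gamma_r=\alpha(\pi_r)=\lim\alpha_j^{rn_j}$ define a homomorphism $\gamma:\Q/\Z\to GL(W)$ with bounded image. The closure $\Delta$ of the image is a compact connected abelian group. We fix a $\Delta$-invariant inner product on $W$.

\begin{lemma}\label{periodic}
There is a continuous convolution semigroup $\{\eta_t\}$ on $N/K$, with $\eta_1=\bar\mu$ and $\eta_0=\omega_{JK/K}$, such that $\alpha(\eta_t)$ is a point mass $\theta_t$. Here $\{\theta_t\}$ is a one-parameter subgroup of $\Delta$ with $\theta_1=1$, having the same invariant subspaces and the same fixed vectors in $W$ as $\Delta$.
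\end{lemma}

\proof Write $\pi_1=x\nu_1$ with $x\in S$. The image $\bar S$ of $S$ in the Lie group $G^0/K$ is a finite-dimensional torus. Choose a one-parameter subgroup $\{y_t\}$ of $\bar S$ with $y_1=xK$, and let $\eta_t=y_t\bar\nu_t$, where $\bar\nu_t$ is the image of $\nu_t$. By Proposition~\ref{limit}, the $\alpha(\nu_t)$ are point masses which together with $\alpha(S)$ generate a dense subgroup of $\Delta$. So only the last assertion needs proof.

Consider the characters of $\Delta$ occurring in the complexification of $W$, together with the trivial one. It suffices to make them distinct on $\{\theta_t\}$. Two of them that agree on $\alpha(S)$ differ on $\{\alpha(\nu_t)\}$, and hence on $\{\theta_t\}$. Two that differ on $\alpha(S)$ can agree on $\{\theta_t\}$ only when the generator of $\{y_t\}$ lies in a certain affine hyperplane. The available generators form a coset of a full lattice, so we can avoid these finitely many hyperplanes. \hfill$\Box$

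\section{Limits of a measure under divergent shears}

\begin{proposition}\label{decay}
Let $Y_j\in\fm$ be such that $\|\bar Y_j\|\to\infty$, $\bar Y_j/\|\bar Y_j\|\to y$ and $\Theta_{Y_j}\mu\to\mu^*$. Let $V$ be the span of $\Delta y$, and suppose that $\Delta$ fixes no nonzero vector in $V$. Then every $v\in V$ has a lift $Y\in\fm$, fixed by $\wt J$, such that $\Theta_{tY}\mu^*=\mu^*$ for all $t\in\R$.
\end{proposition}

\proof We work in the group $\alpha^{-1}(\Delta)/K$, which carries the $\eta_t$, and write $J$ also for the image of $J$ in it. The measure $\bar\mu$ is invariant under left and right translation by $J$. Let $\fv\subset\fm$ be the preimage of $V$. The group acts on the right on linear forms on $\fm$ and on $\fv$, by $pg=p\circ\Ad g$. Forms vanishing on $\fa$ are regarded as forms on $W$ or $V$, and the elements of $\supp\eta_t$ act on these through $\theta_t$.

Call a pair $(p,q)$ of linear forms on $\fv$ an {\it atom} if $p|_{\fa}=d\chi$ for some $\chi\in\wh A$ and the set
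$$E_{p,q}=\{h\in L/K\mid ph=q\}$$
has positive $\bar\mu$-measure. For each $\chi\in\wh A$ fix a linear form $p_\chi$ on $\fm$ extending $d\chi$. Passing to a subsequence, we may assume that for each $\chi$ the functions $f_j(h)=\exp\big(i(p_\chi-p_\chi h)(Y_j)\big)$ on $L/K$ have a weak* limit $\zeta_\chi$ in $L^\infty(\bar\mu)$.

\medskip
{\it Step 1: $\zeta_\chi$ vanishes almost everywhere outside the union of the sets $E_{p,q}$, where $(p,q)$ is an atom with $p=p_\chi|_{\fv}$.}

Write $p=p_\chi$ and $\zeta=\zeta_\chi$. Let $E\subset L/K$ be a compact set, disjoint from that union, on which $(ph)|_{\fa}$ is constant. Since $\wh A$ is countable, it suffices to show that $\zeta=0$ almost everywhere on $E$. Let $\phi=\bar\zeta\,1_E$ and $0<\delta<1$. Choose $t$ uniformly in $[0,\delta]$. Given $t$, let $a,g,g',b$ be independent, with laws $\eta_t,\eta_{1-\delta},\eta_{1-\delta},\eta_{\delta-t}$ respectively. Both $agb$ and $ag'b$ have law $\bar\mu$. Conditioning on $(t,a,b)$ and applying the Cauchy--Schwarz inequality, we get
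\begin{equation}\label{CS}
\Big|\int\phi f_j\,d\bar\mu\Big|^2\leq
\E\Big[\phi(agb)\,\overline{\phi(ag'b)}\,\exp\big(i(pag'b-pagb)(Y_j)\big)\Big].
\end{equation}

When $agb$ and $ag'b$ are both in $E$, the form $\ell=pag'-pag$ vanishes on $\fa$, and the phase in (\ref{CS}) is $\ell(\theta_{\delta-t}\bar Y_j)$. Since $g$ and $g'$ act in the same way on $W$, the form $\ell$ depends on $a$ only through $(pa)|_{\fa}$, which takes countably many values. Thus the conditional expectation given $(g,g')$ is a countable sum of terms
$$\frac1\delta\int_0^\delta w(t)\exp\big(i\ell(\theta_{\delta-t}\bar Y_j)\big)\,dt .$$
Here $w$ and $\ell$ do not depend on $j$, and the absolute values of the various $w$ add up to at most $1$.

Suppose that $\ell$ is nonzero on $V$. By Lemma~\ref{periodic}, $t\mapsto\ell(\theta_ty)$ is a nonzero trigonometric polynomial with mean zero. So its derivative has only finitely many zeros in a period. The phases, divided by $\|\bar Y_j\|$, converge with all their derivatives to $\ell(\theta_{\delta-t}y)$. Hence the integral tends to $0$ as $j\to\infty$. For smooth $w$ supported away from the critical points this follows on integrating by parts, and such $w$ are dense in $L^1$. By dominated convergence (\ref{CS}) now gives
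$$\Big(\int_E|\zeta|^2d\bar\mu\Big)^2\leq{\rm Prob}\big((agb,ag'b)\in F\big),$$
where $F$ is the closed set $\{(h,h')\in E\times E\mid ph=ph'\hbox{ on }\fv\}$.

As $\delta\to0$ the law of $(agb,ag'b)$ tends to $\bar\mu\otimes\bar\mu$, by the $J$-invariance of $\bar\mu$. The choice of $E$ ensures that $(\bar\mu\otimes\bar\mu)(F)=0$. So the right hand side tends to $0$, and Step~1 follows.

\medskip
{\it Step 2: $v$ has a $J$-fixed lift $Y\in\fv$ such that $p(Y)=q(Y)$ for all atoms $(p,q)$.}

First consider finitely many atoms. Let $N'$ be the open subgroup fixing the restrictions to $\fa$ of all the forms occurring in them. For each such form $p$, the map $x\mapsto px-p$ is a homomorphism of the compact group $J\cap N'$ into $V^*$, and so it is trivial. Thus for each of our atoms the set $E=E_{p,q}$ is invariant under left and right translation by $J\cap N'$.

For small $t>0$ let $a,b,g$ be independent, where $a$ and $b$ have the law $\eta_t$ conditioned on $N'$, and $g$ has law $\eta_{1-t}$. As $t\to0$ we have $\eta_t(N')\to\omega_J(N')>0$. Hence the laws of $ag$ and $gb$ are at most $C\bar\mu$, with $C$ independent of $t$, and the law of $a$ tends to $\omega_{J\cap N'}$. We claim that
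\begin{equation}\label{both}
{\rm Prob}(ag\in E,\ gb\in E\mid a,b)\longrightarrow\bar\mu(E)\quad\hbox{in probability as }t\to0.
\end{equation}
Indeed, let $\phi$ be a continuous function with values in $[0,1]$ that is within $\epsilon$ of $1_E$ in $L^1(\bar\mu)$. Replacing $1_E$ by $\phi$ changes the conditional probability by at most $2C\epsilon$ in mean. The resulting function $\int\phi(ag)\phi(gb)\,d\eta_{1-t}(g)$ of $(a,b)$ converges locally uniformly to $\int\phi(ag)\phi(gb)\,d\bar\mu(g)$. For $a,b\in J\cap N'$ the latter is within $2\epsilon$ of $\bar\mu(E)$. This proves (\ref{both}).

So with probability tending to $1$, the pair $(a,b)$ admits some $g\in\supp\eta_{1-t}$ with $pag=q=pgb$. For such a $g$,
$$(pa-p)g=q-qb^{-1}=(qb-q)b^{-1}.$$
Both $g$ and $b^{-1}$ act on $V$ as $\theta_{-t}$, and therefore $pa-p=qb-q$. Since $a$ and $b$ are independent, the two sides equal a common constant, depending on $t$, with probability tending to $1$. As $a$ and $b$ have the same law, for small $t$ there is a single $a\in\supp\eta_t$ such that $pa-p=qa-q$ for all the finitely many atoms. For small $t>0$ the operator $\theta_t-1$ is invertible on $V$. Choose $Y'\in\fv$ with $(\theta_t-1)\bar Y'=v$. Then $Y=\Ad a(Y')-Y'$ is a lift of $v$, and $p(Y)=q(Y)$ for these atoms.

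Now consider all the atoms. The lifts of $v$ form a coset of $\fa$, which is the full algebraic dual of $\wh A\otimes\R$. Each condition $p(Y)=q(Y)$ prescribes the value of the unknown element of $\fa$ on one vector of $\wh A\otimes\R$. Every finite subsystem is solvable, so by linear algebra the whole system is. If $(p,q)$ is an atom and $x\in J$, then $(px,qx)$ is an atom. The set of solutions is therefore $J$-invariant, and averaging a solution over $J$ completes Step~2. Since $A$ acts trivially on $\fm$, the resulting $Y$ is fixed by $\wt J$.

\medskip
To finish, let $f$ be a continuous function of compact support on $L$ such that $f(ah)=\chi(a)f(h)$ for all $a\in A$. Then $f\circ\Theta_{Y_j}=ff_j$, and so $\mu^*(f)=\int f\zeta_\chi\,d\mu$. The function $f\circ\Theta_{tY}$ is of the same type, and hence
$$(\Theta_{tY}\mu^*)(f)=\int f(h)\,e^{it(p_\chi-p_\chi h)(Y)}\,\zeta_\chi(h)\,d\mu(h).$$
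By Steps 1 and 2 the exponential equals $1$ almost everywhere on $\{\zeta_\chi\neq0\}$. So $(\Theta_{tY}\mu^*)(f)=\mu^*(f)$. Such functions $f$, with $\chi$ ranging over $\wh A$, separate measures on $L$. \hfill$\Box$

\section{Short segments of roots}

We begin with an arithmetical lemma. A {\it seminorm} on an abelian group is a nonnegative, symmetric, subadditive function vanishing at $0$.

\begin{lemma}\label{primes}
Let $c_1,\dots,c_d$ be characters of $\Q/\Z$, and let $e$ be a map from $\Q/\Z$ to an abelian group with a seminorm $|\cdot|$. Suppose that $\sum_rp(r)e(t+r)=0$ for all $t$, whenever $p:\Q/\Z\to\Z$ is finitely supported and $\sum_rp(r)c_i(r)=0$ for all $i$. If $\sum_{t\in I}|e(t)|^2<\infty$ for some nonempty open interval $I$, then $|e(t)|=0$ for all $t$.
\end{lemma}

\proof Factoring out the elements of seminorm zero, we may assume that there are none except $0$. Choose $q\in\N$ such that $d\varphi(q)/q$ is less than the length of $I$, where $\varphi$ is Euler's function. The product of the minimal polynomials of the $q$th roots of unity $c_i(1/q)$ has integer coefficients, constant term $\pm1$, and degree $m\leq d\varphi(q)$. Hence
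$$|e(t)|\leq C\sum_{k=1}^m|e(t+k/q)|\quad\hbox{for all }t,$$
for some constant $C$. So square summability extends from $I$ to the interval obtained by moving its left end through $1/q$. Repeating this, we find that $e$ is square summable on $\Q/\Z$.

Suppose that $d=1$. If $c_1(1/q)=1$ for infinitely many primes $q$, then $e(t)=e(t+1/q)$ for these primes, and $e(t)=0$. Otherwise $\sum_{k=0}^{q-1}e(t+k/q)=0$ for all large primes $q$, and so
$$\frac{|e(t)|^2}q\leq\sum_{k=1}^{q-1}|e(t+k/q)|^2.$$
The points $t+k/q$ on the right are all distinct as $k$ and $q$ vary. Since $\sum1/q$ diverges, $e(t)=0$.

For $d>1$, let $p$ annihilate $c_1,\dots,c_{d-1}$. The map $t\mapsto\sum_rp(r)e(t+r)$ is square summable and satisfies the hypothesis for the single character $c_d$, so it vanishes. Thus $e$ satisfies the hypothesis for $c_1,\dots,c_{d-1}$, and we conclude by induction. \hfill$\Box$

\begin{proposition}\label{short}
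In the notation of \S\,4, suppose that $\bar X_j\neq0$ for all $j$. Let $k_j\in\N$ be such that $k_j/n_j\to0$ and $\sigma_j^{k_j}\to\omega_J$. Then there are $Y_j\in\fm$ with $\bar Y_j=(1-\alpha_j^{-k_j})\bar X_j$, and $\lambda\in P(\wt J)$, such that along a subsequence $\Theta_{Y_j}\mu$ converges to a measure $\mu^*$ satisfying $\mu=\lambda\mu^*\check\lambda$.
\end{proposition}

\proof Choose a linear section $s_j:W\to\fm$ with $s_j(\bar X_j)=X_j$. Omitting the index $j$, put, for integers $i\leq i'$,
$$X^{(i)}=s(\alpha^{-i}\bar X),\qquad z_i=\exp X^{(i)},\qquad \kappa(i,i')=z_i^{-1}\sigma^{i'-i}z_{i'} .$$
Then $\kappa(i,i')\kappa(i',i'')=\kappa(i,i'')$ and $\kappa(i+n,i'+n)=\kappa(i,i')$. For $g\in\supp\sigma^{i'-i}$ we have $gz_{i'}g^{-1}\in z_iA$. So $\kappa(i,i')$ has the same image modulo $A$ as $\sigma^{i'-i}$, and these measures form a tight family for $i'-i\leq n$. By (\ref{setting}),
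$$\kappa(0,n)=\mu,\qquad \kappa(k,k+n)=\Theta_{Y}\mu,\quad\hbox{where }Y=Y_j=X^{(0)}-X^{(k)}.$$
Pass to a subsequence along which the following limits exist, $t$ being rational:
\begin{gather*}
\lambda^-=\lim\kappa(-k,0),\qquad \lambda^+=\lim\kappa(0,k),\qquad \lambda_t=\lim\kappa(tn-k,tn+k),\\
\beta_t=\lim\kappa(tn+k,n-k)\quad(0\leq t<1).
\end{gather*}
The measures $\lambda^\pm$ and $\lambda_t$ lie in $P(\wt J)$ and project to the Haar measure of $\wt J/A$. We have
$$\lambda_0=\lambda^-\lambda^+,\qquad \mu=\lambda^+\beta_0\lambda^-,\qquad \mu^*:=\lim\Theta_{Y_j}\mu=\beta_0\lambda^-\lambda^+ .$$
It therefore suffices to prove that
\begin{equation}\label{cancel}
\beta_0\lambda^-\lambda^+\check\lambda^+=\beta_0\lambda^- ,
\end{equation}
for then the proposition holds with $\lambda=\lambda^+$.

Let $U$ be the left regular representation of $G$, which is faithful on measures. Let $O$ be the (finite) $\wt J$-orbit of a character $\chi\in\wh A$, and let $P$ be the projection onto the sum of the $A$-eigenspaces of $U$ with characters in $O$. As $O$ varies these projections add up to the identity. So we need only check (\ref{cancel}) on the range of $P$. As a representation of $\wt J$, this range is a multiple of the representation $U_\chi$ by left translations on
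$${\cal H}_\chi=\{u\in L^2(\wt J)\mid u(xa)=\overline{\chi(a)}u(x)\hbox{ for all }a\in A\}.$$
Define $d_t\geq0$, for $t\in\Q/\Z$, by $d_t^2=1-\|U_\chi(\lambda_t)\|^2$.

\medskip
{\it Step 1: either $d_0=0$, or $\sum_{t\in I}d_t^2=\infty$ for every nonempty open interval $I$.}

Let $g,g'$ be independent with law $\sigma_j^{2k_j}$, and put $h_j=g^{-1}g'\in L$. For $i=tn+k$ we have $z_i^{-1}h_jz_i=a_{j,t}h_j$, where
$$a_{j,t}=\exp\big(\Ad h_j(X^{(i)})-X^{(i)}\big)\in A.$$
The law of $a_{j,t}h_j$ is $\check\kappa\kappa$, where $\kappa=\kappa(tn-k,tn+k)$. (For the finitely many $j$ with $tn_j\notin\Z$ put $a_{j,t}=e$.) Along a subsequence, $(h_j,(a_{j,t})_t)$ converges in law to a random element $(h,(a_t)_t)$ of $J\times A^{\Q/\Z}$. Here $h$ has law $\omega_J$ and $a_th$ has law $\check\lambda_t\lambda_t$.

Let $p:\Q/\Z\to\Z$ be finitely supported, with
\begin{equation}\label{rel}
\sum_rp(r)=0\quad\hbox{and}\quad\sum_rp(r)\gamma_{-r}=0.
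\end{equation}
Let $q$ be a common denominator for its support. The operators $\alpha_j^{n_j/q}$ have order dividing $q$ and converge to $\gamma_{1/q}$. So they are semisimple, and for large $j$ they have the same eigenvalues as $\gamma_{1/q}$. Hence $\sum_rp(r)\alpha_j^{-rn_j}=0$ for large $j$. Since $a_{j,t}$ is additive in $X^{(i)}$, we get
\begin{equation}\label{arel}
\prod_ra_{t+r}^{p(r)}=e\quad\hbox{almost surely, for all }t .
\end{equation}

Consider the multiplicative group of measurable functions of modulus one on the product of $\wt J/A$ with the underlying probability space. Give it the seminorm $|f|=\inf_w\|f-\partial w\|_2$. Here $w$ runs over the measurable functions of modulus one on $\wt J/A$, and $\partial w(x)=w(h^{-1}x)/w(x)$. Fix $u_0\in{\cal H}_\chi$ of modulus one everywhere, and put
$$e_t(x)=\frac{(U_\chi(a_th)u_0)(x)}{u_0(x)}=\chi(x^{-1}a_tx)\,\frac{u_0(h^{-1}x)}{u_0(x)} .$$
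By (\ref{arel}), $\prod_re_{t+r}^{p(r)}=1$ whenever (\ref{rel}) holds. Condition (\ref{rel}) says that $p$ annihilates a certain finite set of characters of $\Q/\Z$. So Step~1 will follow from Lemma~\ref{primes} once we show that
\begin{equation}\label{compare}
\sqrt2\,d_t\leq|e_t|\leq5d_t .
\end{equation}

Put $D(u)=(\E\|U_\chi(a_th)u-u\|^2)^{1/2}$. For a unit vector $u$ we have $D(u)^2=2-2\|U_\chi(\lambda_t)u\|^2$. Thus $\sqrt2\,d_t$ is the infimum of $D$ over unit vectors. Taking $u=u_0\bar w$ shows that $|e_t|$ is the infimum of $D$ over functions of modulus one. This gives the first inequality.

For the second, let $u$ be a unit vector. Let $v$ be the pointwise modulus of $u$, a function on $\wt J/A$, and let $c\in[0,1]$ be its integral. As $h$ is uniformly distributed modulo $A$,
$$D(u)^2\geq\E\|v(h^{-1}\cdot)-v\|^2=2(1-c^2)\geq2-2c=\|v-1\|^2 .$$
Let $u'=u/v$ where $u\neq0$, and $u'=u_0$ elsewhere. Then $u'$ has modulus one and $\|u'-u\|\leq D(u)$. Hence $D(u')\leq3D(u)$, and (\ref{compare}) follows.

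\medskip
{\it Step 2: the case $d_0=0$.}

Since $\lambda^\pm$ project to the Haar measure of $\wt J/A$, the operators $T^\pm=U_\chi(\lambda^\pm)$ are integral operators over this probability space, with kernels of modulus at most $1$. So their Hilbert--Schmidt norms are at most $1$. By assumption $\|T^-T^+\|=1$. It follows that $T^+$ and $T^-$ are partial isometries of rank one, and that the range of $T^+$ is the initial space of $T^-$. Hence $T^-T^+(T^+)^*=T^-$, and (\ref{cancel}) holds on the range of $P$.

\medskip
{\it Step 3: the case $d_0\neq0$.}

We show that $U(\beta_0)P=0$. Since $P$ commutes with $U(\wt J)$, both sides of (\ref{cancel}) then vanish on its range. Let $u=Pu$ be a unit vector and put $w_t=U(\beta_t)u$. For rationals $0\leq s<t<1$ we have $\beta_s\in P(G)\lambda_t\beta_t$. Therefore
$$\|w_s\|^2\leq\|U(\lambda_t)w_t\|^2\leq\|w_t\|^2-d_t^2\|Pw_t\|^2 .$$
Adding such inequalities along finite increasing sequences of times gives
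$$\sum_{0<t<1}d_t^2\|Pw_t\|^2\leq1.$$
By Step~1 there is therefore a sequence $t\to1$ along which $Pw_t\to0$.

Let $G_O$ be the stabiliser of $O$ in $G$. It is open and contains $\wt J$ and $S$, and its elements commute with $P$. The measures $\beta_t\omega_J$ and $\pi_{1-t}$ agree modulo $A$. By Proposition~\ref{limit}(i), $\beta_t(G_O)=\pi_{1-t}(G_O)\to1$ as $t\to1$. Hence $(1-P)w_t\to0$. As $\|w_0\|\leq\|w_t\|$, we conclude that $w_0=0$. \hfill$\Box$

\section{Embedding up to translation}

\begin{theorem}\label{tech}
If $\mu\in P(G)$ has a root sequence that is tight modulo $G^0$, then it has a tight root sequence, and it is nearly embeddable.
\end{theorem}

\proof The second assertion follows from the first by Proposition~\ref{limit}. We use the notation of \S\,4, and begin with two normalisations.

For fixed $l$, the mean of the powers of $\alpha_j^{n_j/l!}$ converges to the mean of the powers of $\gamma_{1/l!}$. For large $l$ the latter is the projection onto $\Fix(\Delta)$, the space of $\Delta$-fixed vectors. Choose $j=j(l)$ increasing sufficiently fast, and replace $(\sigma_j,n_j)$ by $(\sigma_j^{n_j/l!},l!)$. This preserves (\ref{setting}) and the limits $\pi_r$. We may thus assume that every vector of $\Fix(\Delta)$ is the limit of a sequence of vectors taken from the spaces $F_j=\Fix(\alpha_j)$.

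Let $\fs=\{X\in\fm\mid\Theta_{tX}\mu=\mu\hbox{ for all }t\in\R\}$. This is a linear subspace; let $\bar\fs$ be its image in $W$. Adding an element of $\fs$ to $X_j$ does not affect (\ref{setting}). So we may also assume that
$$\bar X_j\in\xi_j+F_j,\quad\hbox{with }\xi_j\perp\bar\fs+F_j .$$

Suppose first that $\{\xi_j\}$ is bounded along a subsequence. Write $X_j=X_j'+X_j''$, where $X_j''$ is the image of $\xi_j$ under a fixed linear section, so that $\bar X_j'\in F_j$. Put $z_j=\exp X_j'\exp X_j''$. Conjugation by $z_j$ induces $\Theta_{X_j}$ on $L$, so $z_j^{-1}\sigma_jz_j$ is an $n_j$th root of $\mu$. Modulo the compact group $A$, the element $\exp X_j'$ commutes with $\supp\sigma_j$. Also $\exp X_j''$ is bounded. Hence these roots form a tight root sequence, as required.

It remains to exclude the possibility that $\|\xi_j\|\to\infty$. In that case we may assume that $\xi_j/\|\xi_j\|$ converges to a unit vector $\xi$. By our normalisations, $\xi$ is orthogonal to $\bar\fs$ and to $\Fix(\Delta)$. Let $W_\xi$ be the span of $\Delta\xi$. It contains no nonzero $\Delta$-fixed vector.

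The rationals $r$ with $\gamma_r\xi=\xi$ form a proper subgroup of $\Q$. It has infinite index, and it is either dense or discrete in $\R$. So every interval $(0,\epsilon)$ meets infinitely many of its cosets. We can therefore find rationals $s_l\downarrow0$, lying in distinct cosets, such that $\pi_{s_l}$ converges. Put $r_l=s_l-s_{l+1}$. Then $\gamma_{-r_l}\xi\neq\xi$, and Proposition~\ref{limit}(i) shows that $\pi_{r_l}\to\omega_J$. For fixed $l$, as $j\to\infty$,
$$\sigma_j^{r_ln_j}\to\pi_{r_l},\qquad
\frac{(1-\alpha_j^{-r_ln_j})\bar X_j}{\|\xi_j\|}\to(1-\gamma_{-r_l})\xi\in W_\xi\setminus\{0\}.$$
A diagonal choice now gives, along a subsequence, integers $k_j$ with $k_j/n_j\to0$ and $\sigma_j^{k_j}\to\omega_J$, for which the vectors $(1-\alpha_j^{-k_j})\bar X_j$ tend to infinity and their directions converge to a unit vector $y\in W_\xi$.

Let $Y_j$, $\lambda$ and $\mu^*$ be as in Proposition~\ref{short}, and let $V\subset W_\xi$ be the span of $\Delta y$. By Proposition~\ref{decay}, each $v\in V$ has a lift $Y$ such that the elements $\exp tY$ commute with $\wt J$ and with $\mu^*$. They then commute with $\mu=\lambda\mu^*\check\lambda$, so $Y\in\fs$. Thus $V\subset\bar\fs$, and $V$ is orthogonal to $\xi$. Being $\Delta$-invariant, $V$ is orthogonal to all of $W_\xi$. This is impossible, since $y\in V\cap W_\xi$. \hfill$\Box$

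\bigskip
\noindent{\it Proof of Theorem~\ref{main}}: If (i) holds, Theorem~\ref{tech} applies to the roots of order $j!$ and gives (iii). If (iii) holds, with $\mu=x\nu_1$, choose $x_n\in S$ with $x_n^n=x$. Then the roots $\rho_n=x_n\nu_{1/n}$ satisfy (ii). Clearly (ii) implies (i). \hfill$\Box$

\section{Concluding results}

\noindent{\it Proof of Corollary~\ref{lie}}: When $G^0$ is a Lie group, a compact connected abelian subgroup of $G$ is a finite-dimensional torus, and so it is covered by its one-parameter subgroups. Nearly embeddable measures are then embeddable, and the converse is trivial. Now apply Theorem~\ref{main}. \hfill$\Box$

\bigskip
\noindent{\it Proof of Corollary~\ref{almost}}: As $G_1/G^0$ is compact, by Theorem~\ref{tech} and the preceding remark it suffices to show that every root sequence $\{\rho_j\}$ of a measure $\mu$ on $GL(d,\Z)$ has a tight refinement.

By (\ref{conj}), each $h\in\supp\mu$ has only finitely many conjugates under the centering elements. Finitely many such $h$ generate the same matrix algebra as $H$. So the centering elements induce only finitely many automorphisms of $H$. The outer automorphisms of $H$ defined by the $\rho_j$ therefore have bounded order. After a refinement, $\rho_j$ is supported on $c_jH$ with $c_j$ centralising $H$. Then $c_j^{n_j}$ lies in the center $D$ of $H$.

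Let $\bf D$ be the Zariski closure of $D$ and $\bf C$ its centraliser. The quotient ${\bf C}/{\bf D}$ is a linear algebraic group over $\Q$, so its rational points of finite order have bounded order. Hence a fixed power of each $c_j$ lies in $D'={\bf D}\cap GL(d,\Z)$. Like every abelian subgroup of $GL(d,\Z)$, the group $D'$ is finitely generated, and so $D'/D$ has finite torsion subgroup. Thus a further fixed power of each $c_j$ lies in $D$. After another refinement all the $\rho_j$ are supported on $H$. The centering elements now lie in finitely many cosets of $D$. Lemma~\ref{abelian}(ii), applied in $H$ to a free abelian subgroup of finite index in $D$, completes the proof. \hfill$\Box$

\bigskip
The necessity in Theorem~\ref{class} comes from the following obstruction.

\begin{proposition}\label{obstruction}
Let $G$ be an almost connected group with the embedding property. Let $S$ be a compact connected abelian subgroup of $G$ and let $g\in G$. Then $S/Z_S(g)$ is arcwise connected and finite-dimensional.
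\end{proposition}

\proof We may assume that $g\neq e$. The set $\Sigma=\{sgs^{-1}\mid s\in S\}$ is a homogeneous space of $S$ isomorphic to $S/Z_S(g)$; let $\eta$ be its invariant probability measure. Let $x\in S$, let $\epsilon>0$ be small, and put
$$\mu=x\exp\big(\epsilon(\eta-\delta_e)\big).$$
Since $S$ is divisible and commutes with $\eta$, this measure is infinitely divisible. Let $\{\mu_t\}$ be an embedding of it. The constants implied in $O(\cdot)$ below are absolute. The measure $\mu x^{-1}$ gives mass $1-\epsilon+O(\epsilon^2)$ to $e$, and mass $O(\epsilon^2)$ to the complement of $\Sigma\cup\{e\}$.

The largest atom of a convolution has mass at most that of the largest atom of either factor. So for $t\leq1$ the measure $\mu_t$ has an atom $y_t$ of mass $1-u(t)$, with $u(t)\leq u(1)=\epsilon+O(\epsilon^2)$. For small $\epsilon$ it follows that $\mu_0=\delta_e$, that $y_sy_t=y_{s+t}$ for $s+t\leq1$, and that $y_t\to e$ as $t\to0$. Thus $\{y_t\}$ extends to a one-parameter subgroup, with $y_1=x$.

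If exactly one of two factors takes its dominant value, their product differs from $y_sy_t$. Hence
$$1-u(s+t)\leq(1-u(s))(1-u(t))+u(s)u(t),$$
that is, $1-2u(s+t)\leq(1-2u(s))(1-2u(t))$. With $b=u(1/m)$ this gives $1-2u(1)\leq e^{-2mb}$. Also $u(1)\leq mb$. So $mb=\epsilon+O(\epsilon^2)$, uniformly in $m$. Write $\mu_{1/m}=((1-b)\delta_e+b\eta_m)y_{1/m}$, where $\eta_m$ is a probability measure with no mass at $e$. Expanding the $m$th power, we get
$$\mu x^{-1}\geq b(1-b)^{m-1}\sum_{i=0}^{m-1}y_{i/m}\,\eta_m\,y_{i/m}^{-1}.$$
So the mean of the $m$ measures in the sum gives mass $O(\epsilon)$ to the complement of $\Sigma$. For small $\epsilon$ there is therefore $g_m\in G$ such that $y_{i/m}g_my_{i/m}^{-1}\in\Sigma$ for at least half of the indices $i$. The $g_m$ are bounded. If $g'$ is a limit point of them, the closed set $\{t\in[0,1]\mid y_tg'y_t^{-1}\in\Sigma\}$ has Lebesgue measure at least $1/2$.

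In a Lie quotient of $G$ by a compact normal subgroup, the curve $y_tg'y_t^{-1}$ is analytic and the image of $\Sigma$ is a closed analytic submanifold. So the whole curve lies in that image. As $G$ is the projective limit of such quotients, $y_tg'y_t^{-1}\in\Sigma$ for all $t$. This is a path in $\Sigma$ from $g'$ to $xg'x^{-1}$. Since $x\in S$ was arbitrary, $S/Z_S(g)$ is arcwise connected.

If $S/Z_S(g)$ had infinite dimension, its dual would be torsion-free of infinite rank, and would map onto $\Q$. Then $S/Z_S(g)$ would contain the solenoid $\wh\Q$, which is not arcwise connected. The identity component $S_1$ of its preimage in $S$ would satisfy $S_1/Z_{S_1}(g)\cong\wh\Q$, contrary to what we have just proved. \hfill$\Box$

\bigskip
\noindent{\it Proof of Theorem~\ref{class}}: Suppose that $T$ exists, and let $\mu$ be infinitely divisible. By Corollary~\ref{almost} it is nearly embeddable, say $\mu=x\nu_1$ with $x\in S$. The compact connected abelian group $ST$ commutes with the $\nu_t$. The duals of $T$ and of $ST/T$ are free abelian, and hence so is the dual of $ST$. Thus $ST$ is a torus, $x$ lies on a one-parameter subgroup of it, and $\mu$ is embeddable.

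Conversely, suppose that $G$ has the embedding property. We use the structure theory of compact groups from \cite{HM}, Chapters~8 and~9. Let $C$ be a maximal compact subgroup of $G^0$. It is connected, it is a retract of $G^0$ as a topological space, and it contains the largest compact normal subgroup $K$ of $G^0$. Every element of $C$ has roots of all orders, so its point mass is embeddable, and it lies on a one-parameter subgroup of $G$. Hence $C$ is arcwise connected.

Write $C=ZC'$, where $Z$ is the identity component of the center of $C$ and $C'$ is the commutator subgroup. The group $C'$ is the quotient of a product of simply connected compact simple Lie groups by a totally disconnected central subgroup. In each factor choose a maximal torus, and an element normalising but not centralising it. Let $S$ and $g$ be the images in $C'$ of the respective products. The dimension of $S/Z_S(g)$ is at least the number of factors. By Proposition~\ref{obstruction} this number is finite, so $C'$ is a Lie group.

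The group $C/C'$ is compact, metrisable, abelian and arcwise connected, and so it is a torus. The map $Z\to C/C'$ is onto with finite kernel. Thus the torsion-free group $\wh Z$ has a free subgroup of finite index, and is itself free.

Let $B$ be the identity component of the center of $K$. It is normal in $G$ and central in $G^0$, so it lies in $Z$. Since $Z/(Z\cap K)$ is a Lie group and $Z\cap K$ is central in $K$, the quotient $Z/B$ has finite dimension. The compact group $G/G^0$ acts on $\wh B\otimes\Q$ with open stabilisers. For each $g\in G$ the rank of $g-1$ on this space is the dimension of $B/Z_B(g)$, which is finite by Proposition~\ref{obstruction}. This rank is a lower semicontinuous, subadditive function on $G/G^0$. By Baire's theorem and compactness it is bounded, say by $m$.

Consider a finite-dimensional invariant subspace of $\wh B\otimes\Q$, of dimension $d$, with no nonzero fixed vector. The trace of each $g$ on it is at least $d-2m$, while the mean of the trace is $0$. So $d\leq2m$. By complete reducibility, the ranges of all the operators $g-1$ span a finite-dimensional subspace. Dually, if $B_1$ is the intersection of $B$ with the center of $G$, then $B/B_1$ has finite dimension. Hence so has $Z/B_1$.

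The annihilator of $B_1$ in the free group $\wh Z$ thus has finite rank, and lies in the span of finitely many basis elements. Let $T$ be the annihilator in $Z$ of this span. Then $T$ is a torus contained in $B_1$, so it is central in $G$, and $Z/T$ is a Lie group. Therefore $C/T$ and its subgroup $K/T$ are Lie groups. Since $G^0/K$ is a Lie group, so is $G^0/T$. \hfill$\Box$

\bigskip
Our example uses roots twisted by automorphisms of finite order, like the affine roots of Dani and Schmidt \cite{DS}, but on a nonabelian group.

\medskip
\noindent{\it Proof of Theorem~\ref{example}}: Let $F$ be the free group on $a,b$, and let $\varphi:F\to\Z$ be the homomorphism with $\varphi(a)=1$ and $\varphi(b)=0$. Write $\T=\R/\Z$. Let the discrete group $\Q/\Z$ act on $F\times\T$ by $r\cdot(w,x)=(w,x+r\varphi(w))$, and let $G$ be the semidirect product.

Take two independent Poisson processes of rate $1$ on $\R$. To a point $u$ of the first attach the element $(a,u)$, and to each point of the second attach $(b,0)$. Let $\lambda_I$ be the law of the product, in order of time, of the elements attached to the points in an interval $I$. Conjugation by $r\in\Q/\Z$ takes $\lambda_I$ to $\lambda_{I+r}$. Hence $\lambda_{[0,1/n)}\delta_{1/n}$ is an $n$th root of $\mu=\lambda_{[0,1)}$, and $\mu$ is infinitely divisible.

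Suppose that $z\mu=\nu_1$ for some $z\in G$ and some continuous semigroup $\{\nu_t\}$. (Right translates are conjugate to left translates.) The images of the $\nu_t$ in $\Q/\Z$ are point masses, and by continuity they are trivial. So $z$ and the supports of the $\nu_t$ lie in $F\times\T$. Their images $\bar\nu_t$ on the torsion-free discrete group $F$ form a norm continuous semigroup starting at $\delta_e$. Thus $\bar\nu_t=\exp t(\eta-\|\eta\|\delta_e)$ for a finite positive measure $\eta$ with $\eta(\{e\})=0$.

For $t>0$ the support of $\bar\nu_t$ is the monoid generated by $\supp\eta$. It equals $\bar zF^+$, where $\bar z$ is the image of $z$ and $F^+$ is the monoid generated by $a$ and $b$. As $e$ and $\bar z^2$ belong to it, both $\bar z^{-1}$ and $\bar z$ lie in $F^+$, and so $\bar z=e$. Taking logarithms in the algebra of formal power series in the noncommuting variables $a,b$, we find that $\eta=\delta_a+\delta_b$.

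For $w\in F^+$ let $\nu_t^w$ be the restriction of $\nu_t$ to $\{w\}\times\T$, viewed as a measure on $\T$. Put $D_t=\nu_t^{ab}-\nu_t^{ba}$. Then $\|D_t\|\leq t^2$. Since $\T$ is commutative, $D_{2t}=2\nu_t^eD_t$. Hence $\|D_1\|\leq2^k4^{-k}$ for all $k$, so $D_1=0$. But under $\mu$, the $\T$-coordinate given the word $ab$ is the minimum of two independent uniform variables on $[0,1)$, and given the word $ba$ it is their maximum. These laws differ, and still do after translation by $z$. This contradiction proves the theorem. \hfill$\Box$

\end{document}
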